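# From a microscopic chain to the Lifshitz globule: Pseudo-first-order collapse in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of polymer collapse in four dimensions show a two-peaked energy distribution, although the transition of the infinite chain should be second order. The accepted explanation is phenomenological. We prove this pseudo-first-order scenario for a Gaussian ring with short-range two- and three-body forces, the three-body coupling being small but independent of the length $N$. We construct the $\theta$-point, show that the bulk transition there is second order, and find the finite-size scaling function of the free energy. Coil and globule coexist at a shift $s_cN^{-1/3}$, in a window of width $N^{-2/3}$, and intermediate energies have probability at most $\exp(-cN^{1/3})$.

---

Above its upper critical dimension a tricritical point should have classical thermodynamics, but this says little about how a finite system approaches it. The collapse of a single polymer, which de Gennes identified as tricritical [1], is a striking example. From simulations of self-avoiding walks in four dimensions, Owczarek and Prellberg [2] conjectured that for $d\ge4$ the collapse is *pseudo-first-order*. In their picture the energy distribution has two ever sharper peaks, while the latent heat per monomer tends to zero. Here we prove this in four dimensions for a microscopic model with fixed short-range forces.

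The conjecture rests on the theory of Lifshitz, Grosberg and Khokhlov [3,4]. That theory assumes that a $\theta$-state exists, that the second virial coefficient vanishes linearly there while the third stays positive, and that the globule is a mean-field droplet. For $d=4$ it predicts a shift exponent $\psi_p=1/3$, a crossover exponent $\phi=2/3$, a latent heat of order $N^{-1/3}$ and a specific heat of order $N^{1/3}$. Later simulations of walks and trails support it [5].

Rigorous results cover weak attraction on the swollen side [6], directed and prudent walks [7], and the complete graph [8]. The closest is that of Bauerschmidt, Lohmann and Slade [9], who construct the tricritical point of a weakly coupled walk in three dimensions and find its two-point function there. Their method does not reach the dense phase. We know of no earlier proof of the Lifshitz exponents at fixed coupling as $N\to\infty$.

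Let $x_1,\dots,x_N\in\mathbb R^4$ be a ring with standard Gaussian bonds. Fix a continuous, radial, compactly supported probability density $\chi$, and put
$$\varrho=\sum_i\chi(\cdot-x_i),\qquad U=\int\varrho^2,\qquad Z_N(\omega)=\mathbb E\exp\Big(\omega U-g\int\varrho^3\Big).$$
The energy $U$ counts contacts. Throughout, $N$ is a power of two.

The answer involves the Lifshitz functional. Given $\zeta,g_*>0$, let
$$\Lambda(q)=\inf\Big\{\int\tfrac12|\nabla u|^2+g_*u^6:\ \int u^4=q,\ \int u^2\le1\Big\},\qquad \Phi(s)=\max_{q\ge0}\,[\zeta sq-\Lambda(q)].$$
The dilation $u\mapsto\lambda^2u(\lambda\,\cdot)$ preserves $\int u^2$ and multiplies $\int|\nabla u|^2$, $\int u^4$, $\int u^6$ by $\lambda^2,\lambda^4,\lambda^8$. Hence $\Lambda$ is continuous. The Sobolev and Cauchy–Schwarz inequalities give $\Lambda(q)\ge c\sqrt q+g_*q^2$. So $\Lambda(q)/(\zeta q)$ has a positive minimum $s_c$, with smallest and largest minimisers $0<q_-\le q_+<\infty$.

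Thus $\Phi$ vanishes for $s\le s_c$ and has a corner at $s_c$. The arithmetic–geometric mean inequality, which a dilation makes sharp, gives
$$s_c=\frac{3\,(g_*/16)^{1/3}}{\zeta\,C_*},\qquad C_*=\sup_u\frac{\int u^4}{(\int u^2)^{1/3}(\int|\nabla u|^2)^{2/3}(\int u^6)^{1/3}}.$$
Such thresholds are familiar for the cubic–quintic Schrödinger equation [10].

**Theorem.** *For every sufficiently small $g>0$ there are a real $\omega_\theta$, constants $\zeta,g_*>0$ and a real polynomial $P$ of degree at most two with the following properties.*

*(a) For $t=sN^{-1/3}$, uniformly for bounded $s$,*
$$\log Z_N(\omega_\theta+t)=NP(t)+N^{1/3}\,[\Phi(s)+o(1)].$$

*(b) The upper and lower limits of $N^{-1}\log Z_N(\omega_\theta+t)$ as $N\to\infty$ both equal*
$$P(t)+\frac{\zeta^2}{4g_*}\max(t,0)^2+o(t^2)\qquad(t\to0).$$

*(c) There is $\omega_{c,N}=\omega_\theta+(s_c+o(1))N^{-1/3}$ such that the following holds at $\omega=\omega_{c,N}+xN^{-2/3}$, for bounded $x$. For each $0<\eta<q_-/2$ there is $c>0$ such that the scaled energy*
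$$\hat U=\frac{U-NP'(s_cN^{-1/3})}{\zeta N^{2/3}}$$
*lies within $\eta$ of $0$ (coil) or of $[q_-,q_+]$ (globule), except with probability $e^{-cN^{1/3}}$ for large $N$. The log-odds of globule to coil lie between $\zeta q_-x$ and $\zeta q_+x$, up to $o(1)$. In particular, the latent heat per bead is of exact order $N^{-1/3}$, and $N^{-1}\mathrm{Var}\,U$ is of exact order $N^{1/3}$.*

The proof renormalises along the chain until the Lifshitz functional becomes accurate, and then applies large deviations. Decimation along a chain goes back to de Gennes [1]; see [11] for rigorous work on tethered manifolds. We adapt the polymer representation of Brydges, Yau and Slade [12] to configurations of paths, and assign small polymers to single blocks as in [13]. The last stage uses the skeleton argument of [14] and the compactification of [15].

**Scales and configurations.** At scale $n$, a power of two, one bond represents $n$ beads. Lengths are measured so that reference bonds are standard Gaussian. Put
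$$h=(g/n)^{1/3},\quad \epsilon=h^{1/20},\quad \ell=\log^2h,\quad \kappa=\ell^{-20},\quad \nu=e^{-\ell^{2/3}},$$
$$(w_1,w_2,w_3,w_4)=(\epsilon^2h^2,\ \epsilon^3h^2,\ h^3,\ h^4).$$
A step passes to $n'=nL$, where $h^{-\delta_0/8}\le L\le h^{-2\delta_0}$. Primes mark the new scale.

Constants $C,c$ depend only on $\chi$. Both $A\lesssim B$ and $A=\tilde O(B)$ mean $|A|\le\ell^CB$. *Negligible* means smaller than every power of $h$. We first choose $\delta_0$ so that each factor $L^C$ below is at most $\epsilon^{-1/10}$. We then take $g$ so small that each $\ell^C$ is at most $L^{1/100}$.

Tile space by boxes $b$ of side $r\in[\ell^2,2\ell^2]$, centred on $r\mathbb Z^4$. Choose $r'\sqrt L/r$ to be an odd integer, so that each new box $B$ is a union of $\asymp L^2$ old boxes. For a set $X$ of boxes, $X^{(k)}$ is its $k$-neighbourhood in the sup-distance of the box lattice, and $X^+=X^{(4)}$. Sets $X,Y$ are *separated* if $X^+\cap Y^+=\emptyset$. A set is *connected* if it has no partition into two separated parts. At most $C^j$ connected sets of size $j$ contain a given box.

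A bond is a directed segment, and $e$ also denotes its vector. It is *long* if $|e|>\ell$, and *short* otherwise. A *configuration* $S$ is a ring of at least 20 bonds, or a finite union of vertex-disjoint paths of at least two bonds each. We ignore null sets. We use two counts:

- $M(X)$ is the number of bonds with midpoint in $X$, omitting any short bond that is the last of its path.
- $M^+(X)$ is the number of bonds that meet $X^+$.

A box $b$ is *regular* if the bonds meeting $b^{(3)}$ are all short and number at most $\ell^{30}/h$. It is *calm* if, further, they number at most $\ell^{-2}/h$.

**The induction hypothesis.** A complex weight on rings is *admissible* if
$$W=\sum_{X\ \rm finite}K(X)\prod_{b\notin X}I_b,\qquad I_b=e^{-V_b}\,1(b\text{ regular}),\tag{1}$$
where $V$ and $K$ are defined on all configurations and satisfy the following.

(i) They are covariant under the translations and cubic symmetries of the box lattice. $K(X)$ depends only on the bonds meeting $X^+$. It factorises over separated sets, and $K(\emptyset)=1$.

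(ii) $V_b(S)=\sum_{A\subset S}v_b(A)$, where $A$ consists of at most nine short bonds inside $b^{(1)}$, forming $p\in\{1,2,3\}$ disjoint paths. These *$p$-body kernels* obey $|v_b(A)|\le\ell^3w_p$.

(iii) If $b$ is regular, $\operatorname{Re}V_b\ge\kappa\,(hM(b))^3-\epsilon^{1/3}$.

(iv) If $X$ is connected,
$$|K(X)|\le\epsilon^{|X|+1}\min(1,hM^+(X))^4\,e^{-\kappa hM(X)+\gamma\Sigma(X)}.$$
Here $0<\gamma\le10^{-3}$, and $\Sigma(X)$ is the sum of $|e|^2$ over long bonds with midpoint in $X$.

Equation (1) defines $W$ on all other configurations. Note that $|V_b|\le1$ on calm boxes. For $p=2,3$ the running couplings are
$$c_p=\frac1{p!\,r^4}\sum_{k_1,\dots,k_p}\int\mathbb E\,v_b(A_1\cup\dots\cup A_p)\,dy_1\cdots dy_p,\tag{2}$$
where the $A_i$ are independent Gaussian paths of $k_i$ bonds starting at $y_i$. For $p=1$, give every bond the mean $\mu$. By cubic symmetry the right side of (2) is then $c_0+c_1|\mu|^2+O(|\mu|^4)$, which defines $c_1$.

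**One step.** Let $S'$ be a configuration at the new scale. A *joint* $J=(e,f)$ is a pair of consecutive bonds, located at the midpoint of $e$. It is short if both bonds are.

Displace the midpoint of each bond $e$ by an independent Gaussian $z_e$, of variance $1/4$ per coordinate, to a point $y_e$. For each joint, connect $y_e$ to $y_f$ by an independent Brownian bridge of unit duration, sampled in $L$ equal steps. This is the *strand* $S_J$. Let $S$ be the union of the strands, measured in old units.

If $S'$ is a Gaussian ring, the $y_e$ are the positions of a Brownian loop at half-integer times. Hence $S$ is a Gaussian ring too. Until the end of the next proof, $\mathbb E$ is the expectation given $S'$. Strands whose joints share no bond are independent.

Each point of a strand has variance in $[1/4,3/8]$ per coordinate, in new units. In old units its bonds have mean $\mu_J=(e+f)/(2\sqrt L)$ and covariance $\delta_{ij}-1/(2L)$. For short $J$, let $\varphi_J$ be the average density of its first $L$ points, cut off at distance $3\ell'$ from the location of $J$. Otherwise put $\varphi_J=0$. Let $\rho=\sum_J\varphi_J$.

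**Proposition.** *Let $W$ be admissible, with $|c_1|\le w_1'$, $|c_2|\le w_2'$, $|c_3-h^3|\le h^3/2$ and $\gamma':=\gamma+1/\ell\le10^{-3}$. There is $\alpha=\tilde O(Lw_1)$, linear in $v$, such that $W'(S')=e^{\alpha|S'|}\,\mathbb EW(S)$ is admissible at the new scale. Moreover*
$$c_1'=c_1+\tilde O(w_1/L),\quad c_2'=c_2+\tilde O(w_2/L),\quad Lc_3'=c_3+\tilde O(w_3/L).\tag{3}$$
*If $k$ bonds lie in $B^{(1)}$, then*
$$V_B'=\sum_{p=2,3}L^{2-p}\big[c_p+\tilde O(w_p/L)\big]\int_B\rho^p+\tilde O\big(w_1'k+\epsilon^{1/2}w_2'k^2+\epsilon^{1/2}w_3'k^3\big).\tag{4}$$
*The step preserves reality, and holomorphic or continuous dependence on parameters.*

*Proof.* Let $\tilde x$ be a strand minus its mean, in new units. Let $\Xi_J$ be the largest of $|\tilde x(0)|$ and the ratios $|\tilde x(t)-\tilde x(s)|/|t-s|^{1/2}$ over sampling times. Then
$$\mathbb P(\Xi_J>y)\le CL^2e^{-y^2/4}.\tag{5}$$
Call $J$ *tame* if it is short and $\Xi_J\le\ell/4$, and *wild* otherwise. A tame strand has only short bonds and stays within $2\ell'$ of its location. Let $S^0$ be the union of the tame strands.

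*The new potential.* Put $\bar V(Y)=\sum_{b\in Y}V_b1(b\text{ calm})$. Call a connected set $Y$ of old boxes *small* if $|Y|\le\ell$, and *large* otherwise. For a set $\mathcal J$ of joints, let $f_Y(\mathcal J)$ be $K(Y)e^{\bar V(Y)}$ evaluated on the tame strands of $\mathcal J$. Define
$$\hat f_Y(\mathcal A)=\sum_{\mathcal J\subset\mathcal A}(-1)^{|\mathcal A\setminus\mathcal J|}f_Y(\mathcal J),\qquad \Pi_B=\sum_{b\subset B}\ \sum_{Y\ni b\ \rm small}\frac1{|Y|}\sum_{|\mathcal A|\le3}\mathbb E\hat f_Y(\mathcal A).$$
Provisionally, set
$$V'_B=\mathbb E\sum_{b\subset B}V_b(S^0)-\Pi_B.$$

Assign each term to the set $A'$ of bonds of the joints it involves. An old path meets at most two consecutive strands. Also $\hat f_Y(\mathcal A)=0$ unless every strand of $\mathcal A$ is tame and meets $Y^+$. So $V'_B$ has the form required in (ii).

Suppose $A'$ has $p$ components. The contributions of $\Pi_B$, and of old kernels with more than $p$ components, are at most $L^Cw_{p+1}\le\epsilon^{1/2}w'_p$. It remains to treat old $p$-body kernels whose paths lie in different components of $A'$, and hence are independent. By (5), the tameness conditions can be dropped with negligible error.

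Let $p=2$ or $3$. In old units, let $y$ be the starting point of one path, $\xi$ its bond vectors, and $y_b$ the centre of $b$. Given $y$, the vector $\xi$ has mean $\tilde O(L^{-1/2})$ and covariance $1+O(1/L)$. On the support of $v_b$, the joint density of $(y,\xi)$ is therefore
$$(\text{density of }y\text{ at }y_b)\times(\text{standard density of }\xi)\times\big[1+\lambda(y-y_b,\xi)+\tilde O(1/L)\big],$$
where $\lambda=\tilde O(L^{-1/2})$ is linear. The linear terms integrate to zero, because $v_b$ is invariant under inversion through $y_b$.

Now sum over starting times and over $b\subset B$. The logarithm of a one-point density has derivatives $\tilde O(1)$ in the new units of space and time. So the midpoint rule, and the last eight starting times, cause relative errors $\tilde O(1/L)$. Up to negligible terms, the contribution to $A'=J_1\cup\dots\cup J_p$ is
$$p!\,L^{2-p}\big[c_p+\tilde O(w_p/L)\big]\int_B\varphi_{J_1}\cdots\varphi_{J_p}.\tag{6}$$
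If a path straddles two strands, the contribution is bounded by the error term of (6), with $J_i$ the first of the two joints.

Let $p=1$, and sum over all $B$. The function $\sum_bv_b$ is $r$-periodic in $y$, and given $\xi$ the variance of $y$ is at least $L/5$. By Poisson summation it may be replaced, with negligible error, by its average over a period. That average is a function of $\xi$ with cubic symmetry.

Expand its expectation in the mean and covariance of $\xi$. For a path inside $S_J$ we get a constant, plus a multiple of $|\mu_J|^2$, plus $\tilde O(w_1/L^2)$. For each of the boundedly many straddling paths we get a constant plus $\tilde O(w_1/L)$. Thus, on short bonds,
$$\sum_Bv'_B(e,f)=\alpha_2+\tfrac14c_1|e+f|^2+\tilde O(w_1/L).\tag{7}$$
The corresponding sum is $\alpha_3+\tilde O(w_1/L)$ for three-bond paths, and $\tilde O(w_1/L)$ for all other paths. Here $\alpha_2,\alpha_3=\tilde O(Lw_1)$. Put $\alpha=\alpha_2+\alpha_3$.

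Summing (6) gives (4), since tuples of touching joints are again terms with fewer components. For now the one-body error in (4) is $L^Cw_1k$; we reduce it at the end.

A short joint located in $B$ has each of its first $L/\ell$ points in $B$ with probability at least $c$. For regular $B$, Jensen's inequality therefore gives
$$\int_B\rho^3\ge c\,\ell^{-19}M(B)^3.\tag{8}$$
With (4) this proves (iii) at the new scale, with either size of one-body error.

*The new activities.* Write $S_{\mathcal W}$ for the union of the strands of $\mathcal W$. Möbius inversion over sets $\mathcal W$ of wild joints gives
$$W(S)=\sum_{\mathcal W}\ \sum_{\mathcal W_1\subset\mathcal W}(-1)^{|\mathcal W\setminus\mathcal W_1|}\,W(S^0\cup S_{\mathcal W_1}).\tag{9}$$
For each configuration on the right, call $B$ *good* if it is regular for $S'$ and all its old boxes are calm. Otherwise call it *bad*. Put
$$D_B=\sum_{b\subset B}V_b-V'_B,\qquad \Delta_B=1(B\text{ good})\,e^{-D_B}-1.$$
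Then $1(B\text{ good})\prod_{b\subset B}I_b=I'_B(1+\Delta_B)$. Decompose (1) according to the set $\mathcal B$ of bad boxes, and expand in $\Delta$:
$$W=\sum_{\mathcal B,\mathcal D,\{Y\}}1(\mathcal B\text{ bad})\prod_{\substack{b\subset\mathcal B\\ b\notin\bigcup Y}}I_b\ \prod_YK(Y)e^{\bar V(Y\setminus\mathcal B)}\prod_{B\in\mathcal D}\Delta_B\prod_{B\notin\mathcal B}I'_B.\tag{10}$$
Here $\mathcal D\cap\mathcal B=\emptyset$, and the $Y$ are connected and mutually separated. Split each small $Y$ into $|Y|$ copies of weight $1/|Y|$, one rooted at each of its boxes.

Give each object a *footprint*, a connected set of new boxes.

- For $J\in\mathcal W$: the boxes met by its strand or its two bonds.
- For $B\in\mathcal B$: the set $B^{(4)}$, and all boxes met by long bonds of $S'$ that meet $B^{(4)}$.
- For $B\in\mathcal D$: the box $B$.
- For a small $Y$: the new box containing its root.
- For a large $Y$: all new boxes that it meets.

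Define $K'(X)$ as the expected sum of the terms of (9)–(10) whose footprints have union $X$, omitting the factors $I'_B$ with $B\notin X$. Then $\mathbb EW$ has the form (1).

These terms involve only bonds of $S'$ that meet $X^{(3)}$. For separated sets the sums factorise and the factors are independent. This proves (i). No cutoff depends on the values of $V$ or $K$, and the bounds below give absolute convergence. The last sentence of the Proposition follows.

Fix a connected $X$. If $M^+(X)=0$, then $K'(X)=0$ by locality. Otherwise put $\bar m=\min(1,h'M^+(X))\ge h'$ and $\Sigma=\Sigma(X)$. We claim that
$$|K'(X)|\le(\epsilon'/2)^{|X|+1}\,\bar m^4\,e^{-2\kappa'h'M(X)+\gamma'\Sigma}.\tag{11}$$

We bound the terms by a product of three random factors, and estimate each in $L^3$. Hölder's inequality gives $\|\prod F_i\|_3\le\prod\|F_i\|_{3k}$ whenever the $F_i$ fall into $k$ classes, each consisting of independent variables. Three classes suffice for joints.

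*First factor: decay at high density.* The function $\Gamma(x)=x^3/(1+x)^2$ is convex and lies between $\frac14\min(x,x^3)$ and $\min(x,x^3)$. By (iii) and (iv), each old box in $\mathcal B$ supplies a factor $\exp(\epsilon^{1/3}-\kappa\Gamma(hM(b)))$, whether or not it belongs to some $Y$.

Let $N_B$ count the tame strands located in $B$ that have at least $cL/\ell$ bond midpoints in $B$. As in the proof of (8), each short joint located in $B$ is counted with probability at least $c$. With $x=h'N_B$, Jensen's inequality gives
$$\kappa\sum_{b\subset B}\Gamma(hM(b))\ge c\kappa\min\big((x/\ell)^3,\ L^{4/3}x/\ell\big)\ge\ell\kappa x-1.$$
So each $B\in\mathcal B$ supplies $Ce^{-\ell\kappa h'N_B}$.

Every other box of $X$ supplies $|I'_B|\le Ce^{-\ell\kappa h'M(B)}$. We may also discard a factor $\Delta_B$ and keep one of these two bounds, because
$$|I'_B\Delta_B|\le\prod_{b\subset B}|I_b|+|I'_B|.$$
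For each of the $2^{|X|}$ choices, the product over $X$ has $L^3$ norm at most
$$C^{|X|}\exp\big(-c\ell\kappa h'M(X)+\ell^{-2}\Sigma\big).\tag{12}$$
The last term allows for bonds that are long or are followed by a long bond.

*Second factor: wild strands.* The factors $e^{\gamma\Sigma(Y)}$ multiply to at most $\prod_{J\in\mathcal W}G_J$, where $G_J=\exp(\gamma\sum|e|^2)$ with the sum over the long bonds of $S_J$.

Suppose $|\mu_J|\le\ell/2$, and let $\xi_i$ be the centred bonds. Then
$$G_J^{18}\le\prod_i\big(1+e^{-\ell^2/32}e^{|\xi_i|^2/4}\big).$$
The covariance of $\xi$ is at most the identity, so $\mathbb EG_J^{18}\le(1+4e^{-\ell^2/32})^L\le2$.

Suppose instead $|\mu_J|>\ell/2$. The squared bonds of $S_J$ sum to $|y_f-y_e|^2$, in new units, plus a chi-square variable with $4(L-1)$ degrees of freedom. We have
$$|y_f-y_e|^2\le2|\tfrac e2-z_e|^2+2|\tfrac f2+z_f|^2.$$
The two such terms belonging to one bond $e$ add up to $|e|^2+4|z_e|^2$. We may therefore extract one overall factor $e^{\gamma\Sigma}$, and replace each of these $G_J$ by a variable of $L^{18}$ norm at most $e^{CL}$. The longer bond $e_J$ of such a joint satisfies $L\le4|e_J|^2/\ell^2$.

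The size $F_J$ of the footprint of $J$ is at most $C(1+|e_J|/r'+\Xi_J^2/r'^2)$. To see this, cut the strand into that many equal time intervals. Put
$$\Omega_J=2G_J\,\nu^{-CF_J}\,1(J\text{ wild}),$$
where the 2 counts the choice of $\mathcal W_1$. By (5), $\|\Omega_J\|_9\le\nu$ for short joints. For the others, $\|1+\Omega_J\|_9\le\exp(C\ell^{-4/3}|e_J|^2)$. Taking the product over joints whose bonds lie in $X$,
$$e^{\gamma\Sigma}\Big\|\prod_J(1+\Omega_J)\Big\|_3\le\exp\big((\gamma+C\ell^{-4/3})\Sigma+\nu M(X)\big).\tag{13}$$

*Third factor: a small weight for each box.* Let $X_1$ be the boxes of $X$ within distance 8 of either a long bond counted in $\Sigma$, or a box $B\in X$ with $h'M(B)>\ell^{25}$. Then
$$\nu^{-|X_1|}\le\exp\big(C\ell^{-4/3}\Sigma+\kappa h'M(X)\big).\tag{14}$$
In a nonzero term every irregular box of $X$ belongs to $\mathcal B$, and its whole footprint then lies in $X_1$. Let $X_2$ be the boxes of $X$ within distance 8 of the footprints of $\mathcal W$.

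Put $\bar K(Y)=(e\epsilon)^{|Y|+1}\min(1,hM^+(Y))^4$. Evaluating on $S^0$, define
$$\Theta_B=\nu+1(B\text{ regular})\Big[|\Delta_B|+\sum_{Y\text{ small, meeting }B}\bar K(Y)\Big]+\sum_{B_1\in B^{(4)}}1(B_1\text{ regular and bad}).$$
A large $Y$ meets at most $C|Y|/\ell$ new boxes, so a factor $\epsilon^{|Y|/2}$ pays $\nu$ for each of them. After this payment, the sum over all families of sets $Y$ meeting a given new box is at most 2.

A box of $X\setminus(X_1\cup X_2)$ lies in some footprint, and the factors near it do not see $\mathcal W_1$. It therefore carries one of the terms of $\Theta_B$. On $X_1\cup X_2$ we discard $\Delta_B$. The remaining sum is then at most
$$C^{|X|}\prod_{B\in X\setminus(X_1\cup X_2)}\Theta_B\le C^{|X|}\,\nu^{-|X_1|-|X_2|}\prod_{B\in X}\Theta_B.$$
The factor $\nu^{-|X_2|}$ was included in the $\Omega_J$. The $\Theta_B$ have a bounded range of dependence. By (12)–(14), for an absolute constant $p_0$,
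$$|K'(X)|\le C^{|X|}e^{-2\kappa'h'M(X)+\gamma'\Sigma}\prod_{B\in X}\|\Theta_B\|_{p_0}.\tag{15}$$

To estimate $\Theta_B$ we use McDiarmid's inequality [16]. If changing the $i$th of a set of independent variables changes a real function by at most $d_i$, then a deviation $y$ from its mean has probability at most $2\exp(-2y^2/\sum d_i^2)$.

Let $B$ be regular, with $k\lesssim1/h'$ bonds in $B^{(1)}$. The variables are $O(k)$ displacements and bridges, each affecting at most two strands. For $b\subset B$, the count $M^+(b)$ has mean $\lesssim k/L\lesssim L^{-2/3}/h$ and fluctuations of size $CL\sqrt k$. So $B$ is bad with negligible probability.

For $B\in X$ we also have $h'k\lesssim\bar m$. The fluctuations of $D_B$ have size
$$L^C(w_1+w_2k+w_3k^2)\sqrt k\le L^C\epsilon^2\bar m^2.$$
Its mean is $\Pi_B$, and $|\Pi_B|\le L^Ch^4k^3$. The sum of $\bar K(Y)$ is at most $L^C\epsilon^2\bar m^4$. Hence
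$$\|\Theta_B\|_{p_0}\le L^C\epsilon^2\bar m^2,\qquad \mathbb E\Delta_B=-\Pi_B+O(L^C\epsilon^4\bar m^4).\tag{16}$$
Now (15) proves (11) whenever $|X|\ge2$.

*A single box.* If $X=\{B\}$, then $\mathcal B=\emptyset$ and we may take $B$ regular. Terms with a wild strand or a large $Y$ carry an extra negligible factor. Terms with at least two factors $\Delta_B$ or $K(Y)$ contribute $I'_B\,O(L^C\epsilon^4\bar m^4)$. By (16), up to the same error, what remains is
$$I'_B\sum_{b\subset B}\ \sum_{Y\ni b\ \rm small}\frac{\mathbb ER_Y}{|Y|},\qquad R_Y=f_Y(\text{all joints})-\sum_{|\mathcal A|\le3}\hat f_Y(\mathcal A).$$
Suppose $j$ tame strands meet $Y^+$, each with at most $i$ bonds. Then $R_Y=0$ if $j\le3$, and (iv) gives in general
$$|R_Y|\le C(e\epsilon)^{|Y|+1}h^4\,i^4\binom j4.$$

Use old units with the origin in $Y$, and condition on the points $y_e$. Follow each half of a strand from its end. Given the past, it is near $Y^+$ after $t$ further steps with probability $\lesssim(1+t)^{-2}$. So the expected number of further visits is always $\tilde O(1)$. By the Markov property, $i\lesssim1$ except with negligible probability.

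A tame strand can be near $Y^+$ at step $t$ from $y_e$ only if $|y_e|^2\lesssim1+t$. So the conditional probability that $J$ is tame and meets $Y^+$ is
$$\lesssim(1+|y_e|^2)^{-1}+(1+|y_f|^2)^{-1}.$$
Each $y_e$ occurs in at most two joints, and $\mathbb E(1+|y_e|^2)^{-p}\lesssim L^{-p}$ for $p=1,2$. Therefore $\mathbb E\binom j4\lesssim(k/L)^4$.

Summing over the $\asymp L^2$ roots gives
$$\sum_{b,Y}|\mathbb ER_Y|\lesssim\epsilon^2L^{-2}(hk)^4\lesssim\epsilon^2L^{-2/3}\bar m^4.$$
Since $\epsilon'^2=\epsilon^2L^{-1/30}$, this completes the proof of (11).

*The one-body terms.* Move each one-body term $v'_B(A)$ to the box containing the midpoint of the first bond of $A$. This adds $\sum_{B_1}F(B,B_1)$ to $V'_B$, where $F$ is antisymmetric and vanishes unless the boxes are adjacent. For regular $B$ we have $|F|\le h$.

The representation (1) is preserved if $K'(X)$ is multiplied by $\exp\sum F(B,B_1)$, summed over regular $B\notin X$ and $B_1\in X$. This factor respects (i) and has modulus at most $2^{|X|}$.

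Finally subtract $\alpha_2$ and $\alpha_3$ from the two- and three-bond one-body kernels, and multiply $K'(X)$ by $e^{\alpha M(X)}$. On rings this multiplies (1) by $e^{\alpha|S'|}$. As $|\alpha|\le\kappa'h'$, (11) gives (iv). Equations (6) and (7) give (ii) and (4), because $\tilde O(w_p/L)\le L^{-1/4}w_p'$ for $p=1,2$. Inserting them in (2) gives (3). ∎

**The first scale.** Divide all lengths by $\sigma\in[0.99,1.01]$, and replace $\chi$ by $\sigma^4\chi(\sigma\,\cdot)$. Relative to the standard ring, the Boltzmann weight becomes $\sigma^{4(N-1)}\prod_be^{-H_b}$, where
$$H_b=\sum_{e:\ \text{midpoint in }b}\Big[\beta|e|^2+\int\chi_e\,(g\sigma^{-8}\varrho^2-a\varrho)\Big].$$
Here $\chi_e$ is centred at the start of $e$, and $\varrho=\sum_e\chi_e$. The physical values are $\beta=(\sigma^2-1)/2$ and $a=\sigma^{-4}\omega$. For now let $\beta,a$ be free complex parameters with $|\beta|\le w_1$ and $|a|\le w_2$.

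Let $V_b$ be $H_b$ computed from short bonds only. Then (ii) holds, and
$$c_1=\beta+\tilde O(w_2),\qquad c_2=-a+\tilde O(w_3),\qquad c_3=g\sigma^{-8}(1+O(\nu)).$$
If $k$ short bonds have midpoints in $b$, completing the square and applying Jensen's inequality gives
$$\operatorname{Re}H_b\ge\kappa(hk)^3-\epsilon hk-\Sigma(b)/\ell.$$
This implies (iii).

Expand $\prod_b(I_b+1(b\text{ irregular})e^{-H_b})$, giving each chosen irregular box the footprint of a bad box. This defines $K$. Now $X=X_1$, so (14) and the last display give (iv) with $\gamma=3/\ell$. The initial weight is admissible.

**The $\theta$-point.** Let $n_0=1$ and $n_{k+1}=n_kL_k$, where $L_k$ is the least power of two above $h_k^{-\delta_0}$. The $\ell_k$ grow geometrically. So for small $g$ the conditions on $\gamma$ and $c_3$ persist at every step.

Let $\mathbf c_k=(c_1,c_2)$ at scale $n_k$, and $\mathbf c_{-1}=(\beta,-a)$. Let $\mathcal P_k$ be the unit polydisc of the norm $\|z\|_k=\max_p|z_p|/w_{p,k}$. Scale $k$ is reached when $\mathbf c_{j-1}\in\mathcal P_j$ for all $j\le k$. In that case
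$$\|\mathbf c_k-\mathbf c_{k-1}\|_k\le\theta_k,\qquad\theta_0=\epsilon_0^{1/2},\quad\theta_k=L_{k-1}^{-1/4}.$$
The sum $\sum_k\theta_k$ is small.

Suppose inductively that $\mathbf c_{k-1}$ is a holomorphic coordinate ranging over $\mathcal P_k$. Write $\mathbf c_k=\mathcal R_k(\mathbf c_{k-1})$. Cauchy's estimate gives $\|D\mathcal R_k-1\|_k\le2\theta_k$ on $\frac12\mathcal P_k$. Since $\mathcal P_{k+1}\subset\frac18\mathcal P_k$, the contraction principle gives a holomorphic inverse
$$\mathcal R_k^{-1}:\mathcal P_{k+1}\to\tfrac14\mathcal P_k,$$
with Lipschitz constant at most $1/4$ in the respective norms. This continues the induction.

The points $\mathcal R_0^{-1}\circ\cdots\circ\mathcal R_k^{-1}(0)$ converge, uniformly in $\sigma$, to a real point $(\beta_*(\sigma),-a_*(\sigma))$. It depends continuously on $\sigma$, and from it every scale is reached. The intermediate value theorem gives a $\sigma$ with $\beta_*(\sigma)=(\sigma^2-1)/2$. Fix this $\sigma$, and define $\omega_\theta=\sigma^4a_*(\sigma)$. At this point (3) and $\mathbf c_{k+1}\in\mathcal P_{k+2}$ give
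$$|c_{p,k}|\lesssim w_{p,k}/L_k\qquad(p=1,2).\tag{17}$$

Now put $\omega=\omega_\theta+t$ with $t$ complex, and let a dot denote $d/dt$. Initially $\dot{\mathbf c}_{-1}=(0,-\sigma^{-4})$. Suppose that $\mathbf c_{k-1}\in\frac12\mathcal P_k$ and $|\dot c_{1,k-1}|\le|\dot c_{2,k-1}|/\epsilon_k$. Since $w_2/w_1=\epsilon$, the derivative bound gives
$$\dot c_{2,k}=(1+O(\theta_k))\,\dot c_{2,k-1},\qquad|\dot c_{1,k}|\le2|\dot c_{2,k}|/\epsilon_k\le|\dot c_{2,k}|/\epsilon_{k+1}.$$
By induction $|\dot c_{2,k}|\le2$, and both suppositions hold on the disc $|t|\le w_{2,k}/8$.

The $\theta_k$ are summable, as are the relative errors for $c_3$ in (3). So there are $\zeta,g_*>0$ such that, within these discs,
$$\dot c_{2,k}(t)\to-\zeta,\qquad n_kc_{3,k}(t)\to g_*\qquad(k\to\infty).\tag{18}$$

**The last scale.** From now on $g$ is fixed, and constants may depend on it. Let $t=s\tau$, with $s$ real and bounded and $\tau\to0$. Let $n$ be the largest power of two with $w_2\ge\tau\log(1/\tau)$.

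Since $L_{k+1}\le L_k^2$, we can write $n=n_kL$ with $L_k^{1/8}\le L\le L_k^{5/4}$. By (17) and the derivative bounds, the Proposition allows a last step of ratio $L$. By (17) and (18), the coefficients in (4) are then $-\zeta t+o(\tau)$ and $(g_*+o(1))/n$.

Step $j$ contributes $a_j(t)=-\alpha/n_{j+1}$ per bead to $\log Z_N$. This function is holomorphic on $|t|\le w_{2,j}/8$. There it is at most $\ell_j^Cw_{1,j}/n_j\le Ch_j^{1/2}w_{2,j}^2$.

Define $P$ as $4\log\sigma$ plus the sum of the second-order Taylor polynomials of all the $a_j$. The sum converges by Cauchy's estimate. The Taylor remainders for $j<k$ total at most
$$C\tau^2\sum_{j<k}h_j^{1/2}\,\tau/w_{2,j}=o(\tau^2).$$
The polynomials with $j\ge k$, and the constant from the last step, total at most $Ch_k^{1/2}L_k^C\tau^2=o(\tau^2)$. Hence
$$Z_N(\omega_\theta+t)=e^{NP(t)+o(T)}\,\mathbb EW(S),\qquad T=N\tau^2,\tag{19}$$
uniformly for $N\ge\tau^{-3}$.

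Here $S$ is a Gaussian ring of $m=N/n$ bonds, and unprimed symbols now refer to the last scale. The coupling of $S$ to the beads does not depend on $s$. So (19) remains true with any nonnegative translation-invariant function of $S$ inserted on both sides.

Put
$$M_0=n\tau=h^{-0.85+o(1)},\qquad R=(n\tau^2)^{-1/2}=h^{-0.65+o(1)},$$
so that $T=m/R^2$. These are the natural density and radius of the globule. For a regular box, (4) becomes
$$-V_b=\frac{M_0}{R^2}\int_b\Big[(\zeta s+o(1))\Big(\frac\rho{M_0}\Big)^2-(g_*+o(1))\Big(\frac\rho{M_0}\Big)^3\Big]+O(E_b),\tag{20}$$
$$E_b=\epsilon^{1/3}\big[M^+(b)/R^2+\min(1,hM^+(b))^3\big].$$
We have used $w_2k^2\le h^3k^3+w_2^2h^{-3}k$.

Fix a small $\eta>0$, and let $f(x)=(\zeta s+\eta)x^2-(g_*-\eta)x^3$. Choose a smooth cutoff $\vartheta$ that equals $x$ up to a point beyond which $f$ decreases, and is eventually constant. Choose it so that $y\mapsto\vartheta(y^2)^{1/2}$ is nondecreasing and 1-Lipschitz. One cutoff serves for all bounded $s$ and small $\eta$. Then $F=f\circ\vartheta$ is bounded, and $F\ge f$.

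By (8) and (20), $|I_b|$ is at most
$$\bar I_b=\exp\Big[\frac{M_0}{R^2}\int_bF(\rho/M_0)-\kappa\Gamma(hM(b))+CE_b\Big].$$
Since $r^4M_0/R^2\to0$, we also have $e^{-\kappa hM(b)}\le2\bar I_b$. Insert both bounds in (1), use (iv), and drop the requirement that components be separated. This gives
$$W\le e^{\gamma\Sigma+C\sum_bE_b}\prod_b\bar I_b,$$
where $\Sigma$ now counts all long bonds. Counting bonds by their midpoints gives
$$\sum_bE_b\le C\epsilon^{1/3}\Big[T+\sum_b\Gamma(hM(b))+\Sigma\Big].$$
Therefore
$$W\le\exp\Big[2\gamma\Sigma+\frac{M_0}{R^2}\int F(\rho/M_0)+o(T)\Big].\tag{21}$$

For the reverse bound, call $S$ *even* if it has no long bond and $M^+(b)\le\ell^{10}M_0$ for all $b$. Then every box is calm, and $\sum_bE_b=o(T)$. The quotient $W/\prod_bI_b$ is a polymer partition function, with activities at most $\bar K(X)$.

We use the Kotecký–Preiss criterion [17]. It requires that, for each $X_0$, the sum of $\bar K(X)e^{|X|}$ over $X$ not separated from $X_0$ be at most $|X_0|$. This holds since $\epsilon$ is small. It then bounds the absolute logarithm of the partition function by $\sum_X\bar K(X)e^{|X|}\le\sum_bE_b$. So
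$$\log W=-\sum_bV_b+o(T)\qquad\text{for even }S.\tag{22}$$

**The Lifshitz functional.** Put $\hat\rho(y)=\rho(Ry)/M_0$. Divide lengths by $R$. An open Gaussian path of $m_0=\lfloor R^2/\tau\rfloor$ bonds is then a Brownian motion on $[0,1/\tau]$, sampled at spacing $R^{-2}$. Its density $\hat\rho$ has mass at most one. Let $\mathsf L$ be the normalised occupation measure of the Brownian motion, and $p_\delta$ a smooth mollifier of radius $\delta$.

**Lemma.** *Let $F_0$ be smooth and eventually constant, with $F_0(0)=F_0'(0)=0$, and put $\mathcal F(\rho)=\int F_0(\rho)$. For every $\eta>0$,*
$$\lim_{\delta\to0}\limsup_{\tau\to0}\ \tau\log\mathbb P\big(|\mathcal F(\hat\rho)-\mathcal F(\mathsf L*p_\delta)|>\eta\big)=-\infty.$$

*Proof.* The functional $\mathcal F$ is Lipschitz in $L^1$. Condition on every $\lfloor\delta R^2\rfloor$th point, and drop the vanishing fraction of joints not contained in a single bridge. Then $\hat\rho=\sum_i\hat\rho_i$, with $O(1/\delta\tau)$ independent terms of mass $O(\delta\tau)$. Let $\bar\rho$ be the conditional mean.

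Two joints of one bridge, at cyclic distance $j$, overlap with probability at most $C\ell^4(1+j)^{-2}$. Hence
$$\int\mathrm{Var}\,\hat\rho\le\sum_i\mathbb E\|\hat\rho_i\|_2^2\le C\ell^4/M_0\to0.$$
By Taylor's theorem, $\mathcal F(\hat\rho)$ and $\mathcal F(\hat\rho*p_\delta)$ have conditional means $\mathcal F(\bar\rho)+o(1)$ and $\mathcal F(\bar\rho*p_\delta)+o(1)$.

Given its two bond vectors, a joint at time $t$ from the nearer end of its bridge has a Gaussian position, with variance at least $t/2$. Averaging over joints gives $\|\bar\rho-\bar\rho*p_\delta\|_1\le C\sqrt\delta+o(1)$. These bounds are uniform in the conditioning. For small $\delta$, McDiarmid's inequality gives
$$\mathbb P\big(|\mathcal F(\hat\rho)-\mathcal F(\hat\rho*p_\delta)|>\eta/2\big)\le2e^{-c\eta^2/(\delta\tau)}.$$

Finally, $\|(\hat\rho-\mathsf L)*p_\delta\|_1$ is at most $o(1)$ plus $C$ times the fraction of steps during which the Brownian motion oscillates by more than $\ell/R$. This fraction exceeds a given positive number with probability at most $e^{-m_0}$, and $\tau m_0\to\infty$. ∎

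*Upper bound.* Let $\tau=N^{-1/3}$, so that $T=1/\tau$. Put $q(S)=\int\vartheta(\hat\rho)^2$, which is bounded. We claim that for every Lipschitz $\Psi$,
$$\limsup T^{-1}\log\mathbb E\big[We^{T\Psi(q(S))}\big]\le\sup_q\,[\Psi(q)+\zeta sq-\Lambda(q)].\tag{23}$$

Use (21), and open the ring at a cost $Cm^2$. The weight of a bond, including its factor from $e^{2\gamma\Sigma}$, is at most the standard Gaussian density plus $\nu$ times that of variance 2. Realise each bond of the second kind as two Brownian steps. If there are $j$ of them, the joints differ from those of the regularly sampled path in $O(j+1)$ places. Each such difference changes the exponent by $O(R^{-2})$. So removing $e^{2\gamma\Sigma}$ costs at most $C(1+C\nu)^m=O(1)$.

By the Lemma we may now replace $\hat\rho$ by $\mathsf L*p_\delta$, letting $\delta\to0$ at the end.

Mukherjee and Varadhan [15] prove a large deviation principle for $\mathsf L$ modulo translations. It holds on the compact space of countable collections $\{\mu_i\}$ of measures modulo translations, with total mass at most one. The rate is $\sum_i\frac12\int|\nabla\sqrt{\mu_i}|^2$. The topology makes $\sum_i\int f_k\,d\mu_i^{\otimes k}$ continuous for each $k\ge2$ and each continuous translation-invariant $f_k$ that vanishes when its arguments separate.

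In particular $\sum_i\int(\mu_i*p_\delta)^k$ is continuous. Approximating $F_0(x)/x^2$ by polynomials shows that $\sum_i\mathcal F(\mu_i*p_\delta)$ is continuous too. So Varadhan's lemma applies.

The functions $u_i=\vartheta(\mu_i*p_\delta)^{1/2}$ satisfy $\sum_i\int u_i^2\le1$ and $\int|\nabla u_i|^2\le\int|\nabla\sqrt{\mu_i}|^2$. Placing them far apart and using the continuity of $\Lambda$ gives
$$\sum_i\int\big(\tfrac12|\nabla u_i|^2+g_*u_i^6\big)\ge\Lambda\Big(\sum_i\int u_i^4\Big).$$
Letting $\eta\to0$ proves (23).

*Lower bound.* Let $u>0$ be smooth, with $\int u^2=1$, and proportional to $e^{-|y|}$ outside a ball. Such functions suffice to approach $\Phi(s)$, since surplus mass can be spread out at vanishing cost.

Let $\mathbb Q$ be the law of the diffusion $X_t$ with drift $\nabla\log u$, started at 0. On $[0,1/\tau]$,
$$\frac{d\mathbb P}{d\mathbb Q}=\frac{u(0)}{u(X_{1/\tau})}\exp\int_0^{1/\tau}\frac{\Delta u}{2u}(X_t)\,dt.$$
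This is always at least $e^{-C/\tau}$, so the Lemma also holds under $\mathbb Q$. By the ergodic theorem $\mathsf L\to u^2$, and $\tau$ times the exponent tends to $-\frac12\int|\nabla u|^2$.

The drift is bounded. So the transition density is at most $Ct^{-2}e^{-c|x-y|^2/t}$ for $t\le1$ [18], and is bounded thereafter. The conditional expectation of all future contributions to $\rho(y)$ is therefore at most $CM_0$. For $M^+(b)$ it is at most $C\ell^8M_0$.

Expanding powers in time order gives $\mathbb E_{\mathbb Q}\int\hat\rho^4\le C$, and an exponential tail for $M^+(b)/(\ell^8M_0)$. The first bound lets us remove the cutoff in the Lemma. With $\mathbb Q$-probability tending to one, the path thus has three properties:

- It is even, with a factor 2 to spare in the density bound.
- It stays within $R\ell/4$ of its start, in bond units.
- It has $\int\hat\rho^p=\int u^{2p}+o(1)$ for $p=2,3$.

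Call such a path a *droplet*. Droplets have $\mathbb P$-probability at least $\exp[-\tau^{-1}(\frac12\int|\nabla u|^2+o(1))]$.

Put $k=\lceil R\ell\rceil$, which is both $o(M_0)$ and $o(1/\tau)$. Place $\lfloor m/m_0\rfloor$ droplets along a line at spacing $R\ell$, and delete the last $2k$ bonds of each. Use these bonds to join successive droplets and close the ring. Keep each new vertex within distance 1 of its own point in an equally spaced sequence along a straight segment, with spacing $O(1)$.

This costs $e^{-Ck}$ per droplet and keeps the ring even. It changes $\int\hat\rho^p$ by $o(1)$ per droplet. If $N=\tau^{-3}$, no bonds are left over. Otherwise put the remainder in a straight hairpin of unit spacing, whose cost $e^{-Cm_0}$ disappears if $N\to\infty$ first. In either case, (20) and (22) give
$$\liminf T^{-1}\log\mathbb EW\ge\Phi(s).\tag{24}$$

**Proof of the Theorem.** Equations (19), (23) and (24) hold along any convergent sequence of values of $s$. With $\Psi=0$ they give (a).

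For (b), let $N\to\infty$ before $\tau\to0$. In (21) use $\int\rho\le m$ and
$$F(x)\le\frac{\max(\zeta s+\eta,0)^2}{4(g_*-\eta)}\,x.$$
The factor $e^{2\gamma\Sigma}$ costs at most $Cm^2(1+\nu)^m$. This gives the upper bound.

For the lower bound use (24), with $s=-1$ when $t<0$ and with $s$ large when $t>0$. Take a trial function with $u^2$ close to $\zeta s/(2g_*)$ on a ball of the matching volume. Its gradient term is $O(\sqrt s)$, so $\Phi(s)/s^2\to\zeta^2/(4g_*)$. This proves (b).

For (c), let $\tau=N^{-1/3}$, and let $\langle\cdot\rangle_s$ be the joint Gibbs average over the beads and $S$. Put $U_s=(U-NP'(s\tau))/(\zeta N^{2/3})$. Apply (19) and (23) at $s+\lambda$ with $\Psi(q)=-\zeta\lambda q$, and divide by (a). For $|\lambda|\le1$ this gives
$$\big\langle e^{\lambda\zeta T(U_s-q(S))}\big\rangle_s\le e^{T(P''\lambda^2/2+o(1))}.$$
Small $\lambda$ of either sign shows that $|U_s-q(S)|\le\eta$, except with probability $e^{-cT}$. The values $\lambda=\pm1$ give uniform exponential tails for $U_s$.

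Next apply (23) at $s$, taking for $\Psi$ a small multiple of a bounded function that vanishes near the maximisers of $\zeta sq-\Lambda(q)$. This puts $q(S)$ within $\eta$ of those maximisers, except with probability $e^{-cT}$.

For $s<s_c$ the only maximiser is 0. For $s>s_c$ all maximisers are at least $q_+$. At $s_c$ they lie in $\{0\}\cup[q_-,q_+]$. Also $\hat U=U_s+P''(s-s_c)/\zeta$. The probability that $\hat U>q_-/2$ is continuous in $s$, so it equals $1/2$ at some $s_N\to s_c$.

Define $\omega_{c,N}=\omega_\theta+s_N\tau$. Shifting $\omega$ by $xN^{-2/3}$ reweights the measure by $e^{\zeta x\hat U}$. The concentration and tail bounds now give every statement in (c). ∎

In conclusion, the three assumptions of Lifshitz theory hold for a weakly coupled short-range chain in four dimensions. Its bulk transition is second order, while every long finite ring passes through coil–globule coexistence, with $\psi_p=1/3$ and $\phi=2/3$ as conjectured in [2]. The proof does not cover the strictly self-avoiding walk, dimensions above four, or the radius of gyration. We have also not shown that $q_-=q_+$. That would follow from uniqueness of the optimiser for $C_*$ up to symmetries, and would make the crossover function exactly logistic.
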